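\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\gl}{\mathfrak l}
\newcommand{\gu}{\mathfrak u}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\arrow}{\longrightarrow}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\qedsymbol}{$\blacksquare$}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
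\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE\bf Manifolds with parallel differential forms\\[3mm]
and non-formal locally symmetric spaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\hspace{0.1\linewidth}
\begin{minipage}[t]{0.8\linewidth}
{\bf Abstract}\\
Let $X$ be the symmetric space of $SO(p,q)$, with $p$ odd and
$p+q\geq 13$. We prove that $X$ has a compact quotient whose de Rham
algebra is not formal, unless $X$ is K\"ahler or quaternionic-K\"ahler.
For $p,q\geq 3$ these quotients are irreducible Riemannian manifolds
with parallel differential forms, and their rank can be arbitrarily
large. The obstruction is a fourfold Massey product of totally geodesic
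cycles arranged along the root system $A_3$. We express it through a
Pontryagin class, and show that it is non-trivial by pairing it with an
explicit Siegel cusp form of genus 2.
\end{minipage}
}

{\small\tableofcontents}

\section{Introduction}

\subsection{Holonomy groups and formality}

A manifold is called {\bf formal} if a chain of quasi-isomorphisms of
differential graded (DG-) algebras joins its de Rham algebra to its
cohomology. Compact K\"ahler manifolds are formal \cite{DGMS}, as a
consequence of the identities satisfied by the K\"ahler form.
M.~Verbitsky \cite{V} extended these identities to an arbitrary parallel
form, with a view to proving formality for other holonomy groups.

A locally irreducible manifold with a parallel form of intermediate
degree either has special holonomy or is locally symmetric. For compact
manifolds, the question of formality stands as follows.

\medskip
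\begin{center}
\begin{tabular}{|l|l|}
\hline
Geometry & Always formal?\\
\hline
holonomy $U(n)$, $SU(n)$, $Sp(n)$ & yes \cite{DGMS}\\
quaternionic-K\"ahler, positive & yes \cite{AK}\\
quaternionic-K\"ahler, negative & open\\
holonomy $G_2$ & no \cite{MM}\\
holonomy $Spin(7)$ & no \cite{Baz}\\
locally symmetric, compact type & yes (E.~Cartan)\\
locally symmetric, non-compact type & no (this paper)\\
\hline
\end{tabular}
\end{center}
\medskip

In the last line, real hyperbolic manifolds are known to give non-formal
examples, but they have no parallel forms of intermediate degree. We know
of no earlier non-formal compact quotient of an irreducible symmetric
space of rank greater than one. These quotients are arithmetic, and in
several ways they resemble projective manifolds. For instance, for
orthogonal groups the primitive cohomology of low degree is spanned by
totally geodesic cycles, and also by restrictions of holomorphic forms
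from a Shimura variety \cite{BMM}.

\subsection{Formality for orthogonal groups}

Put $X_{p,q}=SO_0(p,q)/(SO(p)\times SO(q))$. This space has rank
$\min(p,q)$ and holonomy $SO(p)\times SO(q)$. When $p,q\geq 3$, the
Pontryagin forms of its tautological bundles give non-zero parallel
forms. For $p$ odd, it is K\"ahler if $q=2$ and quaternionic-K\"ahler if
$q=4$. We show that in large dimension all other cases are non-formal.

\begin{theorem}\label{main}
Let $p$ be odd, $q\geq1$, $p+q\geq 13$ and $q\neq 2,4$. Then $X_{p,q}$
has compact quotients, in infinitely many commensurability classes, which
are not formal.
\end{theorem}

\begin{proof}
See Subsection \ref{end}.
\end{proof}

Thus formality fails for infinitely many irreducible holonomy groups with
parallel forms, and for cocompact lattices of arbitrarily large rank. In
type $B_n$, $n\geq 6$, the theorem covers every non-compact real form
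except the Hermitian and the quaternionic one. It does not decide the
quaternionic-K\"ahler case (see Remark \ref{qk}), nor the case when $p$
and $q$ are both even.

\subsection{Special cycles and Massey products}

The manifolds $M$ which we use contain many totally geodesic cycles of
odd codimension $p$. We choose six of them, meeting like the mirrors of
the root system $A_3$, and two linear combinations $b,c$ of their classes
with $bc=0$. The Massey product $\langle b,b,b,c\rangle$ is given by a
local computation (Section \ref{massey}). It is a multiple of
$\varpi\mu$, where $\mu$ is a sum of three pairwise intersections and
$\varpi$ is a Pontryagin class. If $M$ is formal, this class is divisible
by $b$.

The main difficulty is to exclude such a division, since $H^*(M)$ is very
large and is not known explicitly. In Section \ref{types} we show that it
would give $\mu=bh$, with $h$ a combination of totally geodesic cycles.
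In Section \ref{siegel} we construct a linear functional on $H^{2p}(M)$
which vanishes on all such $bh$, but not on $\mu$. It comes from the
product of a theta series and an Eisenstein series.

The local computation has several predecessors. For $p=1$ it is closely
related to the non-formality of the triangular Yang--Baxter group on four
strands, found by Bartholdi, Enriquez, Etingof and Rains \cite{BEER} and
studied through resonance varieties by Suciu and Wang \cite{SW}. The top
Pontryagin class of an odd-dimensional bundle plays a similar role in the
work of Khoroshkin and Willwacher on framed little discs \cite{KW}. The
description of $\langle b,\dots,b,c\rangle$ by a twisted differential is
taken from \cite{AS}.

The global argument uses the theta series of Kudla and Millson
\cite{KM86,KM90}, the inner product formula of Rallis and Li
\cite{Ra,Li92}, a theorem of Chen and Zou on local theta lifts
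\cite{CZ}, and the theorem of Bergeron, Millson and Moeglin \cite{BMM}.
The last one rests on Arthur's endoscopic classification; for the final
ingredient of that classification see \cite{HD}.

\section{Massey products of special cycles}\label{massey}

All forms and cohomology groups have complex coefficients. The de Rham
algebra of $M$ is denoted by $\Lambda^*(M)$.

\subsection{An obstruction to formality}

\begin{lemma}\label{obstruction}
Let $A$ be a formal graded commutative DG-algebra. Let $b,c\in A$ be
closed, with $b$ odd, and suppose that $du=bc$ and $dv=bu$. Then $bv$ is
closed, and $[bv]\in[b]\cdot H^*(A)$.
\end{lemma}

\begin{proof}
Let $A_n=A[t]/(t^n)$, with the differential $d+tb$. The exact sequence
$0\to A\stackrel{t^3}\to A_4\to A_3\to0$ has a connecting map
$H^*(A_3)\to H^*(A)$. Denote its image by $J$. Replacing $b$ by $b+df$
conjugates the differential by $e^{tf}$, and does not change $J$. A
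quasi-isomorphism of DG-algebras induces quasi-isomorphisms of the
complexes $A_n$, by induction on $n$, and so preserves $J$. When $d=0$ we
have $J=bA$. Therefore $J=[b]\cdot H^*(A)$ for every formal $A$. Finally,
$(d+tb)(c-tu+t^2v)=t^3bv$, so that $[bv]\in J$.
\end{proof}

\subsection{Arithmetic manifolds}\label{setup}

\begin{definition}
A totally real cubic field $F$, with real places
$\sigma_0,\sigma_1,\sigma_2$, is called {\bf admissible} if it has a
quadratic extension ramified at $\sigma_1$, $\sigma_2$ and at no other
place. We denote by $\chi$ the Hecke character of this extension.
\end{definition}

\begin{claim}\label{fields}
There are infinitely many admissible fields.
\end{claim}

\begin{proof}
For a prime $a$, the polynomial $f(x)=x^3-a(1+4x)$ is Eisenstein. We have
$f(-1)>0$, $f(-1/4)=-1/64$ and $f(0)<0$. So $f$ has one positive root and
two real roots below $-1/4$. Let $F$ be generated by a root $\theta$. Then
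$1+4\theta$ has norm $-64f(-1/4)=1$ and signs $(+,-,-)$. This unit is the
discriminant of $x^2-x-\theta$, which defines the required extension. As
$a$ ramifies in $F$, we obtain infinitely many fields.
\end{proof}

From now on, $F$ is admissible and
\[
p \text{ is odd},\qquad q\geq 6,\qquad m:=p+q\geq13 .
\]
Let $V$ be a quadratic space over $F$, positive definite at $\sigma_1$
and $\sigma_2$, with $q$ positive and $p$ negative squares at $\sigma_0$.
In particular, $V$ is anisotropic. We realize $X=X_{p,q}$ as the space of
negative $p$-planes in $V_{\sigma_0}$. Its tautological bundle $\cT$ is
an oriented Euclidean bundle with an invariant connection. Each $x\in V$
defines a section $s_x$ of $\cT$ by orthogonal projection.

By the Hasse--Minkowski theorem, $V$ contains vectors
$\epsilon_1,\epsilon_2,\epsilon_3$ with $(\epsilon_i,\epsilon_i)=2$ and
$(\epsilon_i,\epsilon_j)=1$ for $i\ne j$. Indices are taken modulo 3. Put
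\[
\delta_i=\epsilon_{i+1}-\epsilon_{i+2},\qquad
\Delta=\{\epsilon_1,\epsilon_2,\epsilon_3,\delta_1,\delta_2,\delta_3\}.
\]
We call the elements of $\Delta$ {\bf roots}; $\pm\Delta$ is the root
system $A_3$. Let $U_0$ be their span. Choose an orthogonal decomposition
$V=U\oplus W$, where $U\supset U_0$ is totally positive of dimension 3 or
4, and $n:=\dim W$ is even. Then $n\geq 10$. Fix an integral
$\mathcal O_F$-lattice $L=L_U\oplus L_W$ containing $\Delta$.

For an integer $N\geq3$, let $\Gamma\subset SO(L)$ be the principal
congruence subgroup of level $N$. The spinor norm takes finitely many
values on $SO(L)$, and each non-trivial value is a non-square at some
finite place. So, for sufficiently divisible $N$, it is trivial on
$\Gamma$. We consider only such $N$. Then $\Gamma$ is the image of
$\Spin(V)(F)\cap K$, where $K\subset\Spin(V)(\A_f)$ is the compact open
subgroup which preserves $L$ and acts trivially on $L/NL$. The quotient
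\[
M=\Gamma\backslash X
\]
is a compact manifold, and $\cT$ descends to an oriented bundle on $M$.

For totally positive $x$, the zero set $X_x$ of $s_x$ is totally geodesic
of codimension $p$, and is co-oriented by $s_x$. Write
$V_f=V\otimes\A_f$. For totally positive $t\in F$ and a $K$-invariant
Schwartz function $\phi\in\cS(V_f)$, the {\bf special class} $Z(t,\phi)$
is the Poincar\'e dual of
\[
\sum_{x\in\Gamma\backslash V,\ (x,x)=t}\phi(x)\,[\Gamma_x\backslash X_x].
\]
By strong approximation for $\Spin(x^\perp)$, the class of each connected
cycle $\Gamma_x\backslash X_x$ is of this form. For a root $\alpha$, let
$\phi_\alpha$ be the characteristic function of the closure of
$\alpha+NL$ in $V_f$, and put
\[
x_\alpha=Z(2,\phi_\alpha)\in H^p(M).
\]

\subsection{Forms attached to the root system}

Let $R=\C[p_1,\dots,p_{(p-1)/2}]$ be the ring of invariant polynomials on
$\mathfrak{so}(p)$, graded so that $\deg p_j=4j$. It acts on
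$\Lambda^*(M)$ through the Pontryagin forms of $\cT$. Let
$\varpi=p_{(p-1)/2}$, with $\varpi=1$ when $p=1$. On a Cartan subalgebra
we have $\varpi=e^2$, where $e$ is the Euler class of $\R^{p-1}$.

A {\bf flat} is a non-zero subspace $\Pi\subset U_0$ spanned by roots.
Put $E_\Pi=\Hom(\Pi_{\sigma_0},\R^p)$. Let $\Omega(\Pi)$ be the Cartan
complex of $SO(p)$-equivariant forms on $E_\Pi$, and $\Omega_c(\Pi)$ its
subcomplex with compact supports. We write $d$ for the equivariant
differential. By the Thom isomorphism \cite{MQ}, integration gives
\begin{equation}\label{thom}
H^{j}(\Omega_c(\Pi))\cong R^{\,j-p\dim\Pi}.
\end{equation}
For $\Pi\subset\Pi'$ we regard $\Omega(\Pi)$ as a subalgebra of
$\Omega(\Pi')$, by pullback. Fix a compactly supported equivariant Thom
form $\tau$ on $\R^p$, odd under $-1$. For a root $\alpha$, let
$\tau_\alpha$ be its pullback under evaluation at $\alpha$.

Let $\cE_\Pi$ be the set of isometric embeddings $\iota:\Pi\to V$ such
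that $\iota\alpha\in\alpha+NL$ for all roots $\alpha\in\Pi$. Each $\iota$
gives a section $x\mapsto s_{\iota x}$ of $\Hom(\Pi_{\sigma_0},\cT)$. The
Chern--Weil map, followed by pullback along this section, is a morphism
of DG-algebras $\iota^*:\Omega(\Pi)\to\Lambda^*(X)$. For
$\omega\in\Omega_c(\Pi)$ put
\[
\Theta_\Pi(\omega)=\sum_{\iota\in\cE_\Pi}\iota^*\omega .
\]
This sum is locally finite and $\Gamma$-invariant. It defines an
$R$-linear map of complexes $\Omega_c(\Pi)\to\Lambda^*(M)$. The form
$\Theta_{F\alpha}(\tau_\alpha)$ represents $x_\alpha$, and we denote it by
the same letter.

\begin{lemma}\label{product}
Let $\omega\in\Omega_c(\Pi)$ and $\omega'\in\Omega_c(\Pi')$. For all large
$N$,
\[
\Theta_\Pi(\omega)\,\Theta_{\Pi'}(\omega')
=\Theta_{\Pi+\Pi'}(\omega\omega').
\]
\end{lemma}

\begin{proof}
Suppose that $\iota^*\omega$ and $\iota'^*\omega'$ are both non-zero at a
point $z\in X$. Let $\alpha\in\Pi$ and $\gamma\in\Pi'$ be roots. The
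vectors $\iota\alpha$, $\iota'\gamma$ have square 2, and their
projections to $z$ are bounded in terms of the supports of $\omega$ and
$\omega'$. Hence $(\iota\alpha,\iota'\gamma)$ is bounded at $\sigma_0$,
independently of $N$. It is bounded at $\sigma_1$ and $\sigma_2$ by
definiteness. Being congruent to $(\alpha,\gamma)$ modulo $N$, it equals
$(\alpha,\gamma)$ when $N$ is large.

Since $V$ is anisotropic, $\iota$ and $\iota'$ now glue to an isometric
embedding of $\Pi+\Pi'$. In type $A$, a root which is a linear
combination of some other roots is an integral combination of them. So
the glued embedding lies in $\cE_{\Pi+\Pi'}$. Conversely, each element of
$\cE_{\Pi+\Pi'}$ restricts to a pair $(\iota,\iota')$.
\end{proof}

\subsection{Computation of the Massey product}

Let $\zeta=e^{2\pi\sqrt{-1}/3}$ and $\rho=\zeta-\zeta^2$, so that
$\rho^2=-3$. Define
\begin{gather*}
b=\sum_{\alpha\in\Delta}b_\alpha x_\alpha
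:=\sum_i(\rho x_{\epsilon_i}+x_{\delta_i}),\qquad
c=\sum_{\alpha\in\Delta}c_\alpha x_\alpha
:=\sum_i\zeta^i(\rho x_{\epsilon_i}+x_{\delta_i}),\\
\mu=\sum_i\zeta^i x_{\epsilon_{i+1}}x_{\epsilon_{i+2}} .
\end{gather*}

\begin{proposition}\label{local}
For all large $N$ there are forms $u,v$ on $M$ such that $du=bc$, $dv=bu$
and $[bv]=\rho\,\varpi\mu$.
\end{proposition}

\begin{proof}
For a flat $\Pi$, put $b_\Pi=\sum_{\alpha\in\Pi}b_\alpha\tau_\alpha$ and
$c_\Pi=\sum_{\alpha\in\Pi}c_\alpha\tau_\alpha$. These forms are odd, so
their squares vanish. Write $B=b_{U_0}$ and $C=c_{U_0}$. In the rest of
the proof, $\Pi$ runs over the two-dimensional flats. We have
$BC=\sum_\Pi b_\Pi c_\Pi$.

\smallskip
{\bf Step 1. The planes.} There are seven flats $\Pi$, listed below. We
orient $\Pi$ and $E_\Pi$ by the first two roots in the list, and compute
determinants in this basis. For a root $\alpha\in\Pi$ put
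$\beta_\alpha=\sum_{\gamma\in\Pi}b_\gamma\det(\gamma,\alpha)$.
\[
\begin{array}{|c|c|c|c|}
\hline
\text{roots in }\Pi & b_\alpha & c_\alpha & \beta_\alpha\\
\hline
\delta_1,\ \delta_2,\ \delta_3 & 1,\ 1,\ 1 & \zeta,\ \zeta^2,\ 1
 & 0,\ 0,\ 0\\
\epsilon_i,\ \delta_i & \rho,\ 1 & \rho\zeta^i,\ \zeta^i & -1,\ \rho\\
\epsilon_{i+1},\ \epsilon_{i+2},\ \delta_i & \rho,\ \rho,\ 1
 & \rho\zeta^{i+1},\ \rho\zeta^{i+2},\ \zeta^i
 & 1-\rho,\ 1+\rho,\ -2\rho\\
\hline
\end{array}
\]
Since $p$ is odd, $\int_{E_\Pi}\tau_\gamma\tau_\alpha=\det(\gamma,\alpha)$.
Hence $\int b_\Pi c_\Pi=\sum c_\alpha\beta_\alpha$. This sum vanishes in
each row; in the third it equals $\rho\zeta^i(-3-\rho^2)$. By
\eqref{thom}, $b_\Pi c_\Pi=du_\Pi$ with $u_\Pi\in\Omega_c(\Pi)$. Averaging,
we make $u_\Pi$ invariant under the map $-1$ of $E_\Pi$. This map
preserves orientation, and changes the sign of the closed form
$b_\Pi u_\Pi$. So $\int b_\Pi u_\Pi=0$, and $b_\Pi u_\Pi=dv_\Pi$ with
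$v_\Pi\in\Omega_c(\Pi)$.

\smallskip
{\bf Step 2. Globalization.} The form $w=\sum_\Pi(B-b_\Pi)u_\Pi$ lies in
$\Omega_c(U_0)$, and $dw=-B^2C=0$. It has degree $3p-1$, so $w=dv_0$ with
$v_0\in\Omega_c(U_0)$, by \eqref{thom}. Next, let
\[
w'=\sum_\Pi(B-b_\Pi)v_\Pi+Bv_0\ \in\Omega_c(U_0).
\]
Then $dw'=-\sum Bb_\Pi u_\Pi-Bw=0$. The degree $4p-2$ of $w'$ differs from
$3p$ by an odd number, so $w'$ is exact in $\Omega_c(U_0)$.

The finitely many forms chosen so far do not depend on $N$. Take $N$ so
large that Lemma \ref{product} applies to them, and put
\[
u=\sum_\Pi\Theta_\Pi(u_\Pi),\qquad
v=\sum_\Pi\Theta_\Pi(v_\Pi)+\Theta_{U_0}(v_0).
\]
Then $du=bc$, $dv=bu$ and
$bv=\sum\Theta_\Pi(b_\Pi v_\Pi)+\Theta_{U_0}(w')$. By \eqref{thom},
\begin{equation}\label{sumplanes}
[bv]=\sum_\Pi\Big(\int_{E_\Pi}b_\Pi v_\Pi\Big)\,x_{\alpha_\Pi}x_{\gamma_\Pi},
\end{equation}
where $\alpha_\Pi,\gamma_\Pi$ are the first two roots listed for $\Pi$.

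\smallskip
{\bf Step 3. The integrals.} As $R^p=0$, we have $\tau=d\eta$ for an
equivariant form $\eta$ on $\R^p$, which we choose odd under $-1$. Let
$f=\sum_{\alpha\in\Pi}b_\alpha\eta_\alpha$, where $\eta_\alpha$ is the
pullback of $\eta$ under evaluation at $\alpha$. This form has even
degree, and $df=b_\Pi$. Integrating by parts twice, we obtain
\[
\int b_\Pi v_\Pi=-\int f\,df\,u_\Pi=\frac12\int f^2b_\Pi c_\Pi .
\]
The last integrand is equivariantly closed and has compact support. We
apply the localization formula \cite[Section 7.2]{BGV} at a generic
element of a Cartan subalgebra. The fixed set in $E_\Pi$ is the plane
$\Pi_{\sigma_0}^*$, and the Euler class of its normal bundle is $e^2$. On
the fixed line in $\R^p$, the form $\tau$ restricts to a 1-form with
integral $e$. So $\eta$ restricts to $e\cdot h$, where $h$ is an odd
function equal to $\pm\frac12$ near $\pm\infty$. Define functions on
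$\Pi_{\sigma_0}^*$ by $g=\sum b_\alpha h(\alpha)$ and
$g'=\sum c_\alpha h(\alpha)$. Then
\[
\int b_\Pi v_\Pi=\frac{e^2}2\int g^2\,dg\,dg'=\frac\varpi6\oint g^3dg',
\]
the last integral being taken over a large circle.

This circle crosses the line $\alpha=0$ twice, and the two crossings
contribute equally. Near the crossing where $\alpha$ increases, we have
$g=\frac12\beta_\alpha+b_\alpha h$ and $dg'=c_\alpha dh$. Integrating
over $-\frac12\leq h\leq\frac12$ gives
\[
\int b_\Pi v_\Pi=\frac{\varpi}{24}\sum_{\alpha\in\Pi}
c_\alpha\beta_\alpha(\beta_\alpha^2+b_\alpha^2).
\]
The sum vanishes in the first two rows of the table. In the third row it
equals
\[
\rho\zeta^i\big(\zeta(-11+3\rho)+\zeta^2(-11-3\rho)+22\big)=24\rho\zeta^i .
\]
Substituting into \eqref{sumplanes} proves the proposition.
\end{proof}

\section{Refined Hodge types}\label{types}

\subsection{The $SO(p)$-invariant cohomology}

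The complexified tangent space of $X$ is $\gp=\C^p\otimes\C^q$. The
isotypic projections of $\Lambda^*\gp$ under $SO(p)\times O(q)$ are
parallel, and commute with the Laplacian. They split $H^*(M)$ into {\bf
refined Hodge types}. The types occurring in a product of two classes
occur in the tensor product of their types. Let $\cI^*\subset H^*(M)$ be
the part on which $SO(p)$ acts trivially. It is a subalgebra, and the
projection $H^*(M)\to\cI^*$ is $\cI^*$-linear.

We recall the description of $H^*(M)$ given by Matsushima's formula and
the theory of Vogan and Zuckerman \cite{VZ}. It is a sum of copies of the
relative Lie algebra cohomology of modules $A_\gq$, where
$\gq=\gl\oplus\gu$ is a $\theta$-stable parabolic subalgebra. Such a
summand has the single $SO(p)\times SO(q)$-type generated by
$\det(\gu\cap\gp)$. Evaluation on
$\det(\gu\cap\gp)\wedge\Lambda^*(\gl\cap\gp)$ identifies it with the
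cohomology of the compact dual symmetric space of $\gl$, shifted by
$\dim(\gu\cap\gp)$. An invariant form acts on it by restriction to
$\gl\cap\gp$, since it has weight zero for the element defining $\gq$.

Let this element have eigenvalues $0,\pm t_i$ on $\C^p$, with
$t_i\geq0$. The $i$-th coordinate of the $SO(p)$-weight of
$\det(\gu\cap\gp)$ is the number of its eigenvalues on $\C^q$ lying in
$(-t_i,t_i]$. So this weight vanishes exactly when
$\gu\cap\gp=\C^p\otimes I$, with $I\subset\C^q$ isotropic. Putting
$r=\dim I$, we obtain
\begin{equation}\label{vz}
\cI^*=\bigoplus_r H_r\otimes H^*(\Gr_r),\qquad H_r\subset H^{rp}(M),
\end{equation}
where $\Gr_r$ is the Grassmannian of oriented $p$-planes in $\R^{m-2r}$.

We need only $r\leq2$. Then $q-2r\geq2$, and
\[
H^*(\Gr_r)=R_r\oplus R_r\nu_r .
\]
Here $R_r$ is the image of $R$, and $\nu_r$ has degree $q-2r$ for even
$q$, and degree $m-2r-1$ for odd $q$. Up to grading, $R_r$ is the
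cohomology of the Grassmannian of $\frac{p-1}2$-planes in a complex space
of dimension $\frac{p-1}2+\lfloor\frac q2\rfloor-r$, and $\varpi$ is the
top Chern class of its tautological bundle. In particular,
\begin{equation}\label{nonzero}
\varpi\neq0\ \text{ in } R_2 .
\end{equation}
Let $S_r$ be the irreducible representation of $O(q)$ whose Young diagram
has $r$ rows of length $p$. A reflection in $O(q-2r)$ acts by $+1$ on
$R_r$ and by $-1$ on $R_r\nu_r$. Therefore $H_r\otimes R_r$ has type
$S_r$, and $H_r\otimes R_r\nu_r$ has type $S_r\otimes\det$.

Since $p$ is odd, the special classes lie in $H_1$
\cite[Subsection 1.13]{BMM}. The converse is the case of codimension $p$
and trivial coefficients in \cite[Theorem 1.14]{BMM}, which needs only
$q>2$ and $m>4$.

\begin{theorem}[Bergeron, Millson, Moeglin]\label{bmm}
The space $H_1$ is spanned by the special classes $Z(t,\phi)$.
\end{theorem}

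\subsection{Division by the Pontryagin class}

\begin{proposition}\label{divide}
Suppose that $\varpi\mu\in b\cdot H^{3p-2}(M)$. Then $\mu=bh$ for a linear
combination $h$ of special classes.
\end{proposition}

\begin{proof}
The constituents of $S_1\otimes S_1$ have at most two rows. Their twists
by $\det$ have at least $q-2\geq 4$ rows. All odd-degree classes of
$\Gr_1$ and $\Gr_2$ have degree greater than $p$.

First, $H_1\cdot H_1\subset H_2$. Indeed, by \eqref{vz}, the only other
summand of $\cI^{2p}$ lies in $H_0\otimes R_0\nu_0$, because
$2p\equiv2\bmod 4$. It has type $\det$, which does not occur in
$S_1\otimes S_1$. In particular, $\mu\in H_2$.

Now let $\varpi\mu=bk$. Projecting, we may assume that $k\in\cI^{3p-2}$.
Only $r=0,1$ contribute to this degree in \eqref{vz}: for $r=2$ we would
need a class of odd degree $p-2$ on $\Gr_2$. Write $k=k'+\sum_jh_j\pi_j$,
where $h_j\in H_1$, $\pi_j\in R^{2p-2}$, and $k'$ has components of types
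$S_0$, $S_0\otimes\det$ and $S_1\otimes\det$. The type $S_2$ does not
occur in $bk'$. Taking the components of type $S_2$, we find
\[
\mu\otimes\varpi=\sum_j(bh_j)\otimes\pi_j\quad\text{in }H_2\otimes R_2 .
\]
By \eqref{nonzero}, there is a linear functional $\ell$ on $R_2$ with
$\ell(\varpi)=1$. Then $\mu=bh$, where $h=\sum\ell(\pi_j)h_j\in H_1$. It
remains to apply Theorem \ref{bmm}.
\end{proof}

\begin{remark}\label{qk}
The condition $q\geq6$ enters through \eqref{nonzero}. For $q=4$ and
$p\geq3$, the class $\varpi\mu$ lies in $H^{4p-2}(M)$, which is dual to
$H^2(M)=0$. So our obstruction vanishes on quaternionic-K\"ahler
quotients.
\end{remark}

\section{Siegel modular forms and non-formality}\label{siegel}

\subsection{Functionals on cohomology}

Let $\Mp$ be the metaplectic cover of $Sp_4$ over the adeles of $F$, and
$\Mp_f$ its finite part. For a quadratic space $V$, it acts on
$\cS(V(\A)^2)$ by the Weil representation $\omega$. We write $T(x)$ for
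the Gram matrix of $x\in V^2$. Let $\cA$ be the space of holomorphic
Hilbert--Siegel cusp forms of genus 2, parallel weight $m/2$ and all
levels (genuine if $m$ is odd). It is an admissible unitary
representation of $\Mp_f$. Fourier expansions are written as
$\sum_Ta_T\mathbf q^T$, where
$\mathbf q^T=\exp(\pi\sqrt{-1}\sum_\sigma\tr\sigma(T)\tau_\sigma)$. For a
holomorphic modular form, only totally positive semi-definite $T$ occur.

The following proposition is a dual form of the injectivity of the
Kudla--Millson lift. It follows from known results, along the lines of
\cite{Li92}, \cite{BF} and \cite[Theorem 1.18]{BMM}. We include the
derivation because we need it at an arbitrary level.

\begin{proposition}\label{functional}
Let $\Psi:\cS(V_f^2)\to\cA$ be an $\Mp_f$-equivariant linear map. Then
there is a linear functional $\lambda$ on $H^{2p}(M)$ such that
\begin{equation}\label{lambda}
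\lambda\big(Z(t,\phi)\,Z(t',\phi')\big)
=\sum_{T_{11}=t,\ T_{22}=t'}a_T\big(\Psi(\phi\otimes\phi')\big)
\end{equation}
for all special classes $Z(t,\phi)$, $Z(t',\phi')$.
\end{proposition}

\begin{proof}
{\bf Step 1. Theta series.} Kudla and Millson \cite{KM86,KM90} attach to
$\phi\in\cS(V_f^2)^K$ a theta series $\theta(g,\phi)$, $g\in\Mp$, with
values in closed $2p$-forms on $M$. It is built from their Schwartz form
$\phi_{KM}$ at $\sigma_0$ and the Gaussians at $\sigma_1,\sigma_2$. Its
cohomology class is a holomorphic modular form of weight $m/2$. The
singular Fourier coefficients are multiples of the Euler class of $\cT$,
which vanishes as $p$ is odd. So we have an equivariant map
\[
[\theta]:\cS(V_f^2)^K\arrow\cA\otimes H^{2p}(M).
\]
The restriction of $[\theta](\phi\otimes\phi')$ to diagonal matrices
$\tau$ is the product of two series of genus one, whose coefficients are
$Z(t,\phi)$ and $Z(t',\phi')$. It is therefore enough to find $\lambda$
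with $\lambda\circ[\theta]=\Psi$ on $\cS(V_f^2)^K$.

By the Petersson product, the equivariant maps $\cS(V_f^2)^K\to\cA$ form
the dual of the space of coinvariants
$D=(\cS(V_f^2)^K\otimes\overline\cA)_{\Mp_f}$. The map
$\lambda\mapsto\lambda\circ[\theta]$ is the transpose of the map
$D\to H^{2p}(M)$ which sends $\phi\otimes\bar f$ to the class of
\[
\theta(\phi,f)=\int\theta(g,\phi)\,\overline{f(g)}\,dg .
\]
We have to show that this map is injective.

The forms $\theta(\phi,f)$ are harmonic. Indeed, in the Weil
representation the Casimir operators of the orthogonal and the symplectic
group satisfy an affine relation, which does not depend on the signature.
The definite case shows that the holomorphic weight $m/2$ corresponds to
the eigenvalue zero, and Kuga's lemma applies. So it suffices to prove
that the $L^2$-product of these forms is non-degenerate on $D$.

\smallskip
{\bf Step 2. The inner product formula.} Since $m>10$, the formula of
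Rallis \cite{Ra}, \cite[Section 2]{Li92} holds with absolutely convergent
integrals:
\begin{equation}\label{rallis}
\big(\theta(\phi,f),\theta(\phi',f')\big)=c_\infty\int_{\Mp_f}
\langle\omega(g)\phi,\phi'\rangle\,\overline{\langle gf,f'\rangle}\,dg .
\end{equation}
Here $c_\infty$ is a non-zero multiple of the analogous archimedean
integral, and does not depend on $f,f',\phi,\phi'$.

The formula is usually stated for integrals over $O(V)$, while ours is
over $\Spin(V)$. The difference is a sum of theta integrals of genus 4,
twisted by the non-trivial characters of
$O(V)(\A)/O(V)(F)\Spin(V)(\A)$. These vanish after unfolding. Indeed, the
stabilizer of four vectors is the orthogonal group of a non-degenerate
space of dimension at least 9, and each such character is non-trivial on
its adelic points.

We check that $c_\infty\neq0$. At each real place, the archimedean
integral is a positive multiple of the squared norm of the projection of
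the Schwartz form to lowest weight vectors of the holomorphic discrete
series of weight $m/2$. The Gaussian is itself such a vector. At
$\sigma_0$, fix $z\in X$, a basis $e_j$ of $z$, and a basis $v_1,v_2$ of
an isotropic plane in $z^\perp\otimes\C$. The value of $\phi_{KM}(x)$ on
$\bigwedge_{j,l}e_j\otimes v_l$ is a non-zero multiple of
\[
\psi(x)=\det\big((x_i,v_l)\big)^p\exp\big(-\pi\tr(x,x)_z\big),
\]
where $(\ ,\ )_z$ is the majorant. By the formula for holomorphic
projection \cite{St}, the value of the projection of $\psi$ at a point
$x$ with $T(x)>0$ is the integral of $\psi(xY^{1/2})$ over positive
matrices $Y$, against a positive weight. The integrand has constant
phase. So this value is non-zero for generic $x$, and $c_\infty\neq0$.

\smallskip
{\bf Step 3. The finite places.} Write $\cA$ as an orthogonal sum of
irreducible representations $\pi=\otimes\pi_v$. Then $D$ is the sum of
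the spaces $\Theta(\pi)^K$, where $\Theta(\pi)=\otimes\Theta(\pi_v)$ and
$\Theta(\pi_v)$ is the full theta lift of $\pi_v$ to $O(V_v)$. This sum is
orthogonal for \eqref{rallis}. Each $V_v$ has Witt index at least 5, so
the local dual pairs are in the stable range. In this range, for unitary
$\pi_v$, the local integral in \eqref{rallis} is a non-zero invariant
form on $\Theta(\pi_v)$ \cite{Li89}, and $\Theta(\pi_v)$ is irreducible
\cite[Section 6]{CZ}. The Euler product converges absolutely. Hence
\eqref{rallis} is a non-zero invariant form on the irreducible
representation $\Theta(\pi)$. It is non-degenerate, and so is its
restriction to $\Theta(\pi)^K$.
\end{proof}

\subsection{A cubic polynomial}

We use the basis $\epsilon_1,\epsilon_2,\epsilon_3$ to identify $U_0$ with
$F^3$, and denote by $\times$ the usual cross product of coordinate
vectors. Put $\xi=\zeta^{-1}$, so that $\rho=\xi^2-\xi$, and let
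\[
P(n)=\sum_i\xi^i\,n_i\,(n_i^2+\rho n_{i+1}^2-\rho n_{i+2}^2).
\]

\begin{claim}\label{cubic}
We have $P(\epsilon_{i+1}\times\epsilon_{i+2})=\xi^i$. For all
$w\in\C^3$,
\[
\sum_{\alpha\in\Delta}b_\alpha P(\alpha\times w)=0 .
\]
\end{claim}

\begin{proof}
The first assertion is clear. For $w=(x,y,z)$ we have
$\epsilon_3\times w=(-y,x,0)$ and $\delta_3\times w=(-z,-z,x+y)$. These
two roots contribute
\[
G(x,y,z)=\rho\xi^2x^3-\rho\xi y^3+3\xi x^2y+3\xi^2xy^2
+(x+y)^3+3z(x+y)^2-2z^3 .
\]
By cyclic symmetry, the whole sum is
$G(x,y,z)+\xi G(y,z,x)+\xi^2G(z,x,y)$, and it is enough to check four
coefficients. Those of $x^2y$, $xy^2$ and $xyz$ are multiples of
$1+\xi+\xi^2=0$. That of $x^3$ is
$\rho(\xi^2-1)+1-2\xi+\xi^2=3\xi-3\xi=0$.
\end{proof}

Let $\tilde P$ be the symmetric trilinear form with
$\tilde P(n,n,n)=P(n)$. For $x,y\in U$, let $x\times y\in F^3$ be the
cross product of their orthogonal projections to $U_0$, and put
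\[
P^\sharp(x,y)=\tilde P\big(\sigma_0(x\times y),\,\sigma_1(x\times y),\,
\sigma_2(x\times y)\big).
\]
This is where we use that $F$ is cubic. The roots have rational
coordinates. So, for roots $\alpha,\gamma$ and any $y\in U$, Claim
\ref{cubic} and its polarization give
\begin{equation}\label{sharp}
P^\sharp(\alpha,\gamma)=P(\alpha\times\gamma),\qquad
\sum_{\alpha\in\Delta}b_\alpha P^\sharp(\alpha,y)=0 .
\end{equation}

\subsection{Construction of the cusp form}

At each real place, $P^\sharp$ is an alternating bilinear form. It is
therefore pluriharmonic, and transforms under $GL_2$ by the determinant.
Hence, for $\phi\in\cS(U_f^2)$, the series
\[
\theta_P(\phi)=\sum_{x\in U^2}P^\sharp(x)\,\phi(x)\,\mathbf q^{T(x)}
\]
is a holomorphic modular form of parallel weight $\frac12\dim U+1$, and
the map $\theta_P$ is $\Mp_f$-equivariant. To reach the weight $m/2$, we
need a form attached to $W$ whose weight is one less than the usual
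weight $n/2$.

\begin{lemma}\label{eisenstein}
There is an $\Mp_f$-equivariant map $E$ from $\cS(W_f^2)$ to holomorphic
modular forms of parallel weight $\kappa=\frac n2-1$, such that
$a_0\big(E(\one_{NL_W}\otimes\one_{NL_W})\big)=N^{-6}$.
\end{lemma}

Here and below, $\one$ denotes the characteristic function of the closure
in the finite adeles.

\begin{proof}
At each finite place $v$, the space $W_v$ contains an isotropic plane.
Let $e_v\in W_v^2$ be a basis of its intersection with $L_{W,v}$. For
$\phi\in\cS(W_v^2)$ consider
\[
I_v(\phi,s)=\int_{GL_2(F_v)}\phi(e_va)\,\chi_v(\det a)\,|\det a|_v^s\,da .
\]
Since $\chi_v$ is unramified, the value of $I_v$ on the characteristic
function of $L_{W,v}^2$ is $L(s,\chi_v)L(s-1,\chi_v)$. The quotient of
$I_v(\phi,s)$ by this factor is entire \cite[Theorem 3.3]{GJ}. Let
$\Phi_v(\phi)$ be its value at $s=1$, and let $\Phi=\otimes_v\Phi_v$. A
change of variables gives
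$\Phi(\one_{NL_W}\otimes\one_{NL_W})=\prod_v|N|_v^2=N^{-6}$.

As $n$ is even, the Weil representation for $W$ factors through $Sp_4$.
The unipotent radical of the Siegel parabolic preserves $\Phi$, because
$T(e_va)=0$. An element $a$ of the Levi factor $GL_2$ acts by
$\phi(x)\mapsto\chi_W(\det a)|\det a|^{n/2}\phi(xa)$, where $\chi_W$ is
the discriminant character. So it multiplies $\Phi$ by
$\chi\chi_W(\det a)\,|\det a|^\kappa$.

The value of $\chi_W$ on $-1$ is $(-1)^{n/2+p}$ at $\sigma_0$, and
$(-1)^{n/2}$ at $\sigma_1$, $\sigma_2$. Since $p$ is odd and $F$ is
admissible, $\chi\chi_W$ takes the value $(-1)^\kappa$ on $-1$ at all
three real places. Thus $g\mapsto\Phi(\omega(g)\phi)$, multiplied by the
archimedean sections of weight $\kappa$, is a section of the
representation induced from $\chi\chi_W|\det|^\kappa$. Let $E(\phi)$ be
its Siegel Eisenstein series. Since $\kappa>3$, this series converges
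absolutely. It is holomorphic of weight $\kappa$, and
$a_0(E(\phi))=\Phi(\phi)$.
\end{proof}

\begin{proposition}\label{detect}
For all large $N$, the class $\mu$ is not of the form $bh$, with $h$ a
linear combination of special classes.
\end{proposition}

\begin{proof}
The Weil representation for $V$ is the tensor product of those for $U$
and $W$. Define
\[
\Psi(\phi_U\otimes\phi_W)=\theta_P(\phi_U)\,E(\phi_W).
\]
This is an equivariant map to holomorphic forms of weight $m/2$. The
polynomial $P^\sharp$ vanishes on linearly dependent pairs, so only
positive definite $T$ occur in these forms. By equivariance the same is
true at every cusp, and $\Psi$ takes values in $\cA$. Let $\lambda$ be the
functional given by Proposition \ref{functional}.

Let $\alpha$ be a root. Then
$\phi_\alpha=\one_{\alpha+NL_U}\otimes\one_{NL_W}$. As $U$ is totally
definite, for large $N$ the only $x\in\alpha+NL_U$ for which $2-(x,x)$ is
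totally non-negative is $x=\alpha$. Consider the right side of
\eqref{lambda} for $(t,\phi)=(2,\phi_\alpha)$ and
$\phi'=\phi'_U\otimes\phi'_W$. Only the terms of $\theta_P$ with first
vector $\alpha$ contribute. They are multiplied by coefficients of $E$ at
semi-definite matrices with zero upper left entry, and such matrices are
diagonal. So the right side of \eqref{lambda} equals
\begin{equation}\label{fj}
\sum_{y\in U}P^\sharp(\alpha,y)\,\phi'_U(y)\;
a_{\operatorname{diag}(0,\,t'-(y,y))}\big(E(\one_{NL_W}\otimes\phi'_W)\big).
\end{equation}
This sum is finite, and depends on $\alpha$ only through
$P^\sharp(\alpha,y)$. Every $\phi'$ is a sum of products
$\phi'_U\otimes\phi'_W$. Hence \eqref{sharp} gives
\[
\lambda\big(b\cdot Z(t',\phi')\big)=0
\]
for every special class $Z(t',\phi')$.

Now take $(t',\phi')=(2,\phi_\gamma)$, for a root $\gamma$. Only $y=\gamma$
contributes to \eqref{fj}, and
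$\lambda(x_\alpha x_\gamma)=N^{-6}P(\alpha\times\gamma)$. By Claim
\ref{cubic},
\[
\lambda(\mu)=N^{-6}\sum_i\zeta^i\xi^i=3N^{-6}\neq0 . \qedhere
\]
\end{proof}

\subsection{Non-formality}\label{end}

\begin{theorem}\label{precise}
Let $p$ be odd, $q\geq6$ and $p+q\geq13$. Let $V$ be a quadratic space
over an admissible field, and $M$ the manifold of level $N$, as in
Subsection \ref{setup}. If $N$ is large, then neither $M$ nor any of its
finite coverings is formal.
\end{theorem}

\begin{proof}
By Propositions \ref{divide} and \ref{detect}, the class $\varpi\mu$ does
not lie in $b\cdot H^*(M)$. By the projection formula, the same holds for
its pullback to a finite covering. On the other hand, Proposition
\ref{local} gives forms $u,v$ with $du=bc$, $dv=bu$ and
$[bv]=\rho\,\varpi\mu$. By Lemma \ref{obstruction}, the de Rham algebra
is not formal over $\C$, and hence it is not formal over $\R$.
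\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $q\in\{1,3,5\}$, then $p\geq8$, and we exchange $p$ and $q$. So we may
assume that $p$ is odd and $q\geq6$. Theorem \ref{precise} gives a
non-formal compact quotient of $X_{p,q}$ for each admissible field $F$.
There are infinitely many such fields by Claim \ref{fields}. The field
$\sigma_0(F)$ is the adjoint trace field of the lattice, so it is an
invariant of the commensurability class.
\end{proof}

{\small
\begin{thebibliography}{DGMS}

\bibitem[AK]{AK} M. Amann, V. Kapovitch, {\em On fibrations with formal
elliptic fibers}, Adv. Math. 231 (2012).

\bibitem[AS]{AS} M. Atiyah, G. Segal, {\em Twisted $K$-theory and
cohomology}, in: Inspired by S. S. Chern, World Scientific, 2006.

\bibitem[Ba]{Baz} Ya. Bazaikin, {\em A compact nonformal manifold with
holonomy $Spin(7)$}, arXiv:2611.29751.

\bibitem[BEER]{BEER} L. Bartholdi, B. Enriquez, P. Etingof, E. Rains,
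{\em Groups and Lie algebras corresponding to the Yang--Baxter
equations}, J. Algebra 305 (2006).

\bibitem[BF]{BF} J. H. Bruinier, J. Funke, {\em On the injectivity of the
Kudla--Millson lift and surjectivity of the Borcherds lift},
arXiv:math/0606178.

\bibitem[BGV]{BGV} N. Berline, E. Getzler, M. Vergne, {\em Heat kernels
and Dirac operators}, Springer, 1992.

\bibitem[BMM]{BMM} N. Bergeron, J. Millson, C. Moeglin, {\em Hodge type
theorems for arithmetic manifolds associated to orthogonal groups}, Int.
Math. Res. Not. (2017). Numbering as in arXiv:1110.3049.

\bibitem[CZ]{CZ} R. Chen, J. Zou, {\em Big theta equals small theta
generically}, arXiv:2309.06343.

\bibitem[DGMS]{DGMS} P. Deligne, Ph. Griffiths, J. Morgan, D. Sullivan,
{\em Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29
(1975).

\bibitem[GJ]{GJ} R. Godement, H. Jacquet, {\em Zeta functions of simple
algebras}, Lecture Notes in Math. 260, Springer, 1972.

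\bibitem[HD]{HD} C. Halleck-Dub\'e, {\em The weighted fundamental lemma
for non-split groups}, arXiv:2611.26750.

\bibitem[KM1]{KM86} S. Kudla, J. Millson, {\em The theta correspondence
and harmonic forms I}, Math. Ann. 274 (1986).

\bibitem[KM2]{KM90} S. Kudla, J. Millson, {\em Intersection numbers of
cycles on locally symmetric spaces and Fourier coefficients of
holomorphic modular forms in several complex variables}, Publ. Math.
IH\'ES 71 (1990).

\bibitem[KW]{KW} A. Khoroshkin, T. Willwacher, {\em Real models for the
framed little $n$-disks operads}, arXiv:1705.08108.

\bibitem[L1]{Li89} J.-S. Li, {\em Singular unitary representations of
classical groups}, Invent. Math. 97 (1989).

\bibitem[L2]{Li92} J.-S. Li, {\em Non-vanishing theorems for the
cohomology of certain arithmetic quotients}, J. reine angew. Math. 428
(1992).

\bibitem[MM]{MM} L. Mart\'in-Merch\'an, {\em Compact holonomy $G_2$
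manifolds need not be formal}, arXiv:2409.04362.

\bibitem[MQ]{MQ} V. Mathai, D. Quillen, {\em Superconnections, Thom
classes, and equivariant differential forms}, Topology 25 (1986).

\bibitem[R]{Ra} S. Rallis, {\em Injectivity properties of liftings
associated to Weil representations}, Compositio Math. 52 (1984).

\bibitem[St]{St} J. Sturm, {\em The critical values of zeta functions
associated to the symplectic group}, Duke Math. J. 48 (1981).

\bibitem[SW]{SW} A. Suciu, H. Wang, {\em Pure virtual braids, resonance,
and formality}, arXiv:1602.04273.

\bibitem[V]{V} M. Verbitsky, {\em Manifolds with parallel differential
forms and K\"ahler identities for $G_2$-manifolds}, arXiv preprint,
February 2005.

\bibitem[VZ]{VZ} D. Vogan, G. Zuckerman, {\em Unitary representations
with non-zero cohomology}, Compositio Math. 53 (1984).

\end{thebibliography}
}

\end{document}
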